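# Galois theory of discrete Painlevé equations

Claude

*Autonomous unpublished manuscript*

**Résumé.** *Nous caractérisons les équations aux différences birationnelles d'ordre deux, préservant l'aire, dont les groupes de Galois non linéaires sont maximaux. Nous en déduisons le groupoïde de Galois et l'irréductibilité de toutes les équations de Painlevé discrètes.*

**Abstract.** We show that the nonlinear Galois groups of a birational area-preserving difference equation of order two are maximal, unless the equation has a rational first integral or comes from an affine map of an algebraic group. We deduce the Galois groupoid of every discrete Painlevé equation, for all parameters and every step of infinite order. Apart from algebraic and Riccati solutions, their solutions cannot be built from linear difference equations, first order difference equations and algebraic differential equations. Finitely many such solutions are differentially independent unless one is algebraic over another.

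## 0. Introduction

### 0.1 Deformations preserving the connection matrix

Birkhoff classified fuchsian systems $\sigma_qX=AX$ by their local data at $0$ and $\infty$ and their connection matrix. Following Etingof, and van der Put and Singer, Sauloy [Sa] showed how these data generate the Galois group.

Deformations of $A$ that preserve the connection matrix obey nonlinear $q$-difference equations (*see* [JS], [ORS]). In rank two with four singular spirals, one finds the $q$-Painlevé VI equation of Jimbo and Sakai:

$$
\frac{y\,\sigma y}{a_3a_4}=\frac{(\sigma z-tb_1)(\sigma z-tb_2)}{(\sigma z-b_3)(\sigma z-b_4)},\qquad
\frac{z\,\sigma z}{b_3b_4}=\frac{(y-ta_1)(y-ta_2)}{(y-a_3)(y-a_4)}.\tag{0}
$$

Here $\sigma f(t)=f(qt)$ and $b_1b_2a_3a_4=q\,a_1a_2b_3b_4$. This is one of the elliptic, multiplicative and additive *discrete Painlevé equations* classified by Sakai [Sk]. We compute the Galois groups of all of them.

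### 0.2 The irreducibility problem

Painlevé asked whether his differential equations define new functions. After the work of K. Nishioka and Umemura (*see* [Um]), galoisian answers were given by Casale [Ca] and by Cantat and Loray [CL], using Malgrange's groupoid [Ma]. Relations between solutions were studied by Nagloo and Pillay [NP].

Much less is known in the discrete case. Granier [Gr] adapted Malgrange's groupoid to $q$-difference equations. S. Nishioka [Ni1, Ni2] proved irreducibility for some of the most degenerate equations, such as the types $A_7^{(1)}$ and $A_6^{(1)}$. Casale and Davy [CD] compute Galois groupoids by confluence to a differential equation, a method that requires the parameters and the step to be very general. To our knowledge, the problem has remained open for (0) with given $q$ and given parameters.

Differential transcendence is understood for linear difference equations [ADH] and for Poincaré functions of order one [Ri]. We obtain it in order two for all area-preserving equations, outside two explicit classes.

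### 0.3 Adapting linear Galois theory

We apply tannakian Galois theory to the variational equations along a generic solution. Variational equations of rational maps were used in a related way in [CR]. An elementary argument shows that only three things can prevent their groups from being maximal: an invariant foliation, an invariant connection, or a differential equation commuting with the difference equation.

The plan of excluding foliations and affine structures comes from [Ca] and [CL]. We carry it out with the birational classification of foliations, as Cantat and Favre [CF] did for ordinary birational maps, and with the structure theorem for flat connections of rank two [CS, LPT]. For Painlevé equations, periods exclude the third obstruction.

### 0.4 Contents of this paper

Chapter 1 defines *special* equations: those with a rational first integral, and those covered by an affine map of $\mathbf G_m^2$ or of an abelian surface. Chapter 2 defines the Galois group $G_r$ of order $r$, a subgroup of the group $\Gamma_r$ of $r$-jets of area-preserving maps. In chapter 3, we prove:

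**3.3.1 Theorem. –** *An area-preserving equation is not special if and only if $G_r=\Gamma_r$ for all $r$, over every extension of the base field.*

Differential transcendence follows in 3.3.2. Chapter 4 treats discrete Painlevé equations, with no restriction on the parameters. Write $\omega$ for the area form and $\eta$ for the invariant differential of the time variable. For (0), these are $dy\wedge dz/yz$ and $dt/t$.

**4.2.2 Corollary. –** *The Galois groupoid of a discrete Painlevé equation consists of all local transformations preserving $\eta$ and $\eta\wedge\omega$.*

**4.3.2 Theorem. –** *Consider a solution that is neither algebraic nor of Riccati type. Its two coordinates and all their derivatives are algebraically independent over every classical extension.*

Classical extensions are obtained by successively solving linear difference equations, first order algebraic difference equations, and algebraic differential equations of any order (4.3.1).

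Chapter 5 deals with relations between several solutions, and with Hénon maps. We do not classify the algebraic solutions, and we do not treat equations of order greater than two.

### General facts and conventions

Fields have characteristic zero and at most the cardinality of the continuum. A *difference field* has an automorphism $\sigma$. A *$(\sigma,\partial)$-field* also has a derivation commuting with $\sigma$. Extensions respect these operators, which extend to algebraic closures. Two extensions of an algebraically closed difference field embed, linearly disjointly, in the fraction field of their tensor product. Angle brackets denote generated differential fields.

Every difference field has an existentially closed extension $k$ with the cardinality of the continuum [CH]. We call such a field *large*. It is isomorphic to $\mathbf C$, and every $\sigma$-semilinear automorphism of an irreducible $k$-variety fixes a $k$-point. In particular, every semilinear automorphism of a finite dimensional $k$-vector space has a basis of fixed vectors.

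We use complex geometry over $k$. Since $\sigma$ is not continuous, we only transport algebraic properties by it.

## 1. Preliminary results

### 1.1 Equations of order two

An *equation* over a difference field $K$ is the function field $L$ of a geometrically integral surface over $K$, with an automorphism $\varphi$ extending $\sigma$. For $L=K(x,y)$, this is a birational system $\sigma x=R(x,y)$, $\sigma y=S(x,y)$.

The equation is *area-preserving* if $\varphi$ fixes a given nonzero $\omega\in\Omega^2_{L/K}$. If $\varphi\omega=c\omega$ with $c\in K^*$, one reaches this case by adjoining an indeterminate $u$ with $\sigma u=u/c$. When $K$ has a derivation, $u$ is taken to be a differential indeterminate.

We write $L_{K'}$ for the equation over an extension $K'$, and $V=\mathrm{Der}_K(L)$ for the tangent module. A *foliation* is a line in the tangent module. For $k$ large, a *cover* is a finite extension $L'$ of $L_k$ with an automorphism $\psi$ extending a positive power of $\varphi$.

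**1.1.1 Definition. –** *An equation is* special *if one of the following holds over some large extension $k$.*

1. *It has a* first integral, *that is, an element of $L_k\setminus k$ fixed by $\varphi$.*
2. *It has a cover $(k(G),\psi)$, where $G$ is $\mathbf G_m^2$ or an abelian surface and $\psi$ is* affine: *it comes from a group isomorphism $G\to G^\sigma$ and a translation.*

An equation that is not special remains so over every extension.

A *generic solution* in an extension $\Omega$ of $K$ is a $K$-embedding $x:L\to\Omega$ with $x\varphi=\sigma x$. For $(\sigma,\partial)$-fields, we call $x$ *free over $K$* if the images of a transcendence basis of $L$ and all their derivatives are algebraically independent over $K$. A *compatible flow* is a derivation of $L$ that extends $\partial$ and commutes with $\varphi$.

### 1.2 First integrals

**1.2.1 Lemma. –** *Let $(L',\psi)$ be a cover. The equation has a first integral in each of the following cases.*

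(a) *$\psi$ acts semilinearly on an $L'$-line and preserves in it a $k$-subspace of finite dimension at least $2$.*

(b) *$\psi$ preserves a subfield of transcendence degree $1$ over $k$.*

In case (b), the subfield is that of a smooth projective curve, on which $\psi$ fixes a point $p$. The functions with a pole of bounded order at $p$ bring us to case (a).

In case (a), the ratio of two independent fixed vectors is a nonconstant $h\in L'$ fixed by $\psi$. The coefficients of its minimal polynomial over $L_k$ are fixed by a power of $\varphi$, and one of them is nonconstant. The elementary symmetric functions of the finite $\varphi$-orbit of that coefficient are fixed by $\varphi$, and one of them is nonconstant. □

### 1.3 The Galois group of a linear system

Difference modules over $(L,\varphi)$ form a tannakian category over $L^\varphi$, with the forgetful fibre functor over $L$ ([Sa], 1.1). The tensor automorphisms of this functor on the subcategory generated by a module form its *intrinsic Galois group* $G$, an algebraic group over $L$. We use three standard consequences of tannakian duality [De]. Let $W$ be any object of the subcategory.

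- **(G1)** $G$ stabilises every $\varphi$-stable subspace of $W$.
- **(G2)** $W^G$ is spanned by vectors fixed by $\varphi$.
- **(G3)** The image of $G$ in $GL(W)$ is the group of $W$, and it is stable under conjugation by $\varphi$.

Applied to ideals, (G1) shows that $G$ stabilises every $\varphi$-stable closed subset of an affine or projective variety built from these objects.

## 2. Local theory

In chapters 2 and 3, all equations are area-preserving.

### 2.1 Frames and variational equations

Let $\Gamma_r$ be the group of $r$-jets of formal maps $y\mapsto g(y)$ of the plane with $g(0)=0$ and jacobian $1$. Let $\tilde\Gamma_r$ be the group of $r$-jets of formal maps
$$(s,y)\mapsto(s,g(s,y)),\qquad g(0,0)=0,\quad \det(\partial g/\partial y)=1.$$

A *frame* with values in an $L$-algebra $R$ is a $K$-morphism $L\to R[[y_1,y_2]]$ whose constant term is the structure map and which takes $\omega$ to $dy_1\wedge dy_2$. If $K$ is a $(\sigma,\partial)$-field, a *moving frame* is a ring morphism $L\to R[[s,y_1,y_2]]$ with the same constant term, equal to $\exp(s\partial)$ on $K$, and taking $\omega$ to $dy_1\wedge dy_2$ modulo $ds$.

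Both kinds exist over $L$. Taylor expansion in a transcendence basis takes $\omega$ to $u\,dy_1\wedge dy_2$ with $u$ a unit, and one then uses $\int u\,dy_1$ as first coordinate.

The $r$-jets of frames and of moving frames form torsors over $L$, under $\Gamma_r$ and $\tilde\Gamma_r$. The action of $\varphi$ on them commutes with these groups. Each representation of the group therefore gives a difference module. A faithful one gives the *variational equation of order $r$*. After choosing a frame, its Galois group is a subgroup
$$G_r\subset\Gamma_r,\qquad\text{resp.}\qquad \tilde G_r\subset\tilde\Gamma_r,$$
defined over $L$.

Write $S^b$ for the irreducible $SL_2$-module of binary forms of degree $b$. Besides $V$, we use the following objects associated with the torsors.

- The affine space of *symplectic connections* on $V$, those without torsion and with $\nabla\omega=0$. Its fibre is $\Gamma_2/SL_2\simeq S^3$.
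- The affine space of derivations of $L$ extending $\partial$. Its fibre is $\tilde\Gamma_1/SL_2\simeq S^1$.
- The spaces $J_r$ and $\tilde J_r$ of arcs $L\to R[s]/(s^{r+1})$ that are $K$-linear, resp. equal to $\exp(s\partial)$ on $K$. Their fibre is the $2r$-dimensional space of jets $s\mapsto y(s)$ with $y(0)=0$.

### 2.2 The three obstructions

**2.2.1 Proposition. –** *Let $k$ be a large extension of $K$. Suppose that no cover of $L_k$ has an invariant foliation, and that $L$ has no invariant symplectic connection. Then $G_r=\Gamma_r$ for all $r$. If moreover $K$ is a $(\sigma,\partial)$-field and there is no compatible flow, then $\tilde G_r=\tilde\Gamma_r$ for all $r$.*

We treat $G=\tilde G_r$. For $G_r$, omit everything that involves $s$. By (G3), we may assume $r\geq2$.

Let $H$ be the image of $G$ in $SL(V)$, and suppose $H\ne SL(V)$. If $H$ is not reductive, its unipotent radical fixes a unique line, which is $\varphi$-stable by (G3). If $H$ is reductive, it is finite or normalises a torus, so it has a nonzero invariant in some $\mathrm{Sym}^mV$ with $m>0$. By (G2), there is then a nonzero binary form fixed by $\varphi$. A power of $\varphi$ preserves each of its linear factors up to scalars, on their splitting field. Both cases are excluded, so $H=SL(V)$.

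Write $\tilde\Gamma_r=SL_2\ltimes U$, with $U$ unipotent. Its Lie algebra is the sum of the irreducible $SL_2$-modules
$$\mathfrak h_{a,b}=\{\text{hamiltonian fields of }s^ah(y),\ h\in S^b\},\qquad b\ge1,\quad 2\le a+b\le r+1,$$
where $\mathfrak h_{0,2}=\mathfrak{sl}_2$. The following brackets are nonzero whenever the right side is, so irreducibility gives
$$[\mathfrak h_{0,3},\mathfrak h_{0,b}]=\mathfrak h_{0,b+1},\qquad[\mathfrak h_{1,1},\mathfrak h_{a,b}]=\mathfrak h_{a+1,b-1}\quad(b\ge2).$$
Thus $\mathfrak h_{0,3}$ and $\mathfrak h_{1,1}$ generate $\mathrm{Lie}\,U$, and $U/[U,U]=S^3\oplus S^1$.

The image of $G\cap U$ in this sum is an $SL_2$-submodule. If it is proper, it projects to zero in one summand $S^b$, because the summands are irreducible and not isomorphic. The image of $G$ in $SL_2\ltimes S^b$ is then reductive, and fixes a point of the corresponding affine space.

That affine space is the fibre over $1$ in an extension of the trivial module. By (G2), it contains a point fixed by $\varphi$. This point is an invariant symplectic connection if $b=3$, and a compatible flow if $b=1$. Both are excluded.

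So $G\cap U$ maps onto $U/[U,U]$. Since $U$ is nilpotent, $G\cap U=U$. □

## 3. Global theory

### 3.1 Invariant foliations

We use the following facts on foliations $\mathcal F$ of complex projective surfaces (*see* [Br1], [Br2], [Mc]).

- **(F1)** There is a smooth projective model $Y$ on which the singularities of $\mathcal F$ are reduced. On such a model, any finite union of curves tangent to $\mathcal F$ has only nodes. A blow-up $\pi$ of a reduced model is reduced, its exceptional curve $E$ is tangent to $\mathcal F$, and $K_{\pi^*\mathcal F}-\pi^*K_{\mathcal F}$ is $0$ or $E$.
- **(F2)** If $\mathcal F$ is not a fibration, only finitely many algebraic curves are tangent to it (Jouanolou).
- **(F3)** If $h^0(Y,mK_{\mathcal F})=0$ for all $m>0$, then $\mathcal F$ is a rational fibration or is birational to a Hilbert modular foliation.
- **(F4)** If $\max_{m>0} h^0(Y,mK_{\mathcal F})=1$, there is a dominant rational map $Z\dashrightarrow Y$, with $Z$ a smooth projective surface, such that the pull-back of $\mathcal F$ is tangent to a nonzero regular vector field.

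**3.1.1 Proposition. –** *If a cover $(L',\psi)$ has an invariant foliation $\mathcal F$, the equation is special.*

Assume that the equation has no first integral. By 1.2.1(b), $\mathcal F$ is not a fibration. Take a reduced model $Y$, and let $D$ be the union of all curves tangent to $\mathcal F$.

By (F1), a blow-up changes $K_{\mathcal F}$ and $K_Y+D$ only by effective exceptional divisors. The spaces
$$H^0(Y,mK_{\mathcal F}),\qquad H^0(Y,m(K_Y+D))$$
therefore do not depend on the reduced model. They are stable under $\psi$, so by 1.2.1(a) they have dimension at most $1$.

This excludes Hilbert modular foliations. For those, the curves resolving the cusps and the elliptic points belong to $D$, so modular forms of parallel weight $2m$ give sections of $m(K_Y+D)$. By (F3), we are in case (F4). Let $v$ be the vector field on $Z$.

*Making $v$ invariant.* Choose a nonzero $\alpha\in H^0(Y,mK_{\mathcal F})$ fixed by $\psi$. Its pull-back to $Z$ is regular, since every curve of $Z$ dominates a curve on some blow-up of $Y$. Hence $\alpha(v^{\otimes m})$ is a nonzero constant.

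So $v$ is defined over the subfield $L''\subset k(Z)$ obtained from $L'$ by extracting an $m$-th root of $\alpha$. The automorphism $\psi$ extends to $L''$ and preserves the line $kv$. After rescaling $v$, it fixes $v$.

*The group.* Let $G\subset\mathrm{Aut}^0(Z)$ be the smallest algebraic subgroup whose Lie algebra contains $v$. It is connected and commutative. It has an open orbit, because $\mathcal F$ is not a fibration. Being commutative and faithful, it acts freely on that orbit. Thus $k(Z)=k(G)$, and $v$ is a translation invariant field generating $G$.

We use the following observation twice. Let $v_1,v_2$ be invariant fields generating commutative algebraic groups $G_1,G_2$ of dimension two. An irreducible closed surface in $G_1\times G_2$ tangent to $(v_1,v_2)$ is stable under the group generated by $(v_1,v_2)$. That group has dimension at least two, so the surface is one of its cosets.

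First apply this to the components of the correspondence on $G$ defined by $k(G)\otimes_{L''}k(G)$. They are tangent to $(v,v)$, so they are graphs of translations. Hence $L''$ is the function field of a quotient of $G$ by a finite subgroup, and we may assume $L''=k(G)$.

Next apply it to the graph of the birational map $G\dashrightarrow G^\sigma$ defined by $\psi$. This shows that $\psi$ is affine.

If $G=\mathbf G_a^2$, the affine functions contradict 1.2.1(a). If $G$ is $\mathbf G_a\times\mathbf G_m$, or an extension of an elliptic curve by $\mathbf G_a$ or $\mathbf G_m$, it has a canonical quotient of dimension one, contradicting 1.2.1(b). So $G$ is $\mathbf G_m^2$ or an abelian surface. □

### 3.2 Invariant connections

We use the following theorem ([LPT], Theorem E, which builds on [CS]).

**(C)** *Let $\nabla$ be a flat meromorphic $\mathfrak{sl}_2$-connection on a complex projective manifold, with differential Galois group $SL_2$. Then one of the following holds.*

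(a) *$\nabla$ is projectively and birationally equivalent to the pull-back of a connection on a curve.*

(b) *$\nabla$ has regular singularities. On a Zariski open set, its projective monodromy is induced by an algebraic map $f$ to a polydisk Shimura orbifold $\mathbf H^N/\Lambda$ and a tautological embedding $\Lambda\subset PSL_2(\mathbf C)$.*

We also use that a smooth variety with a generically finite morphism to $\mathbf H^N/\Lambda'$, with $\Lambda'$ torsion-free of finite index in $\Lambda$, is of log general type. Indeed, it carries a polarised variation of Hodge structure with generically immersive period map [BC].

**3.2.1 Proposition. –** *If $L_k$ has an invariant symplectic connection $\nabla$, the equation is special.*

*Curvature.* The curvature divided by $\omega$ is an invariant traceless endomorphism of $V$. If it is nonzero, its eigenlines give an invariant foliation on a cover, and 3.1.1 applies. We therefore assume that $\nabla$ is flat. Let $H\subset SL_2(k)$ be its differential Galois group.

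*The case $H\ne SL_2$.* The finite extension $L'$ of $L_k$ corresponding to $H^0$ is canonical, so $\varphi$ extends to it. The group $H^0$ is solvable. If it is nontrivial, there are one or two $\nabla$-stable lines over $L'$, and $\varphi^2$ preserves them. If it is trivial, the horizontal vector fields form a $k$-plane, which contains a nonzero fixed vector. In both cases 3.1.1 applies.

From now on $H=SL_2$, and we apply (C).

*The case of a curve.* Suppose that we are in case (a), or in case (b) with $f$ mapping onto a curve. The adjoint connection then has finite Galois group on the general fibres of a certain fibration with connected fibres. The general fibres of any other such fibration dominate the curve, so on them the group is $PSL_2$. This characterises the first fibration algebraically. Hence $\varphi$ preserves it, and 1.2.1(b) applies.

*The remaining case.* We are in case (b), with $f$ generically finite. For a divisorial valuation $\nu$ of $L_k$, let $e_\nu\in\mathbf N^*\cup\{\infty\}$ be the order of the projective local monodromy.

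Since the singularities are regular, $e_\nu$ is also the least ramification index of a finite extension over which the adjoint connection becomes gauge equivalent to one without a pole. It is $\infty$ if there is no such extension. This description is algebraic, so $\varphi$ preserves the function $\nu\mapsto e_\nu$. It therefore preserves the finite dimensional spaces
$$R_m=\{\alpha\in(\Omega^2_{L_k/k})^{\otimes m}\ :\ \mathrm{ord}_\nu\,\alpha\ge-m(1-1/e_\nu)\ \text{ for all }\nu\}.$$
By 1.2.1(a), it suffices to show that some $R_m$ has dimension at least $2$.

Choose a torsion-free normal subgroup $\Lambda'\subset\Lambda$ of finite index. It defines a finite Galois extension $L'$ of $L_k$. Let $Y$ be a resolution of the normalisation in $L'$ of the closure of the image in $\mathbf H^N/\Lambda'$. Then $Y$ is proper over $\mathbf H^N/\Lambda'$ and of log general type.

The Galois group acts on the ring of logarithmic pluricanonical forms of $Y$. This ring has transcendence degree $3$, and so has its ring of invariants. We check that an invariant form $\alpha$ of degree $m$ lies in $R_m$.

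The form has at most a logarithmic pole along each valuation. This is the required bound when $e_\nu=\infty$.

If $e_\nu$ is finite, a valuation $\nu'$ of $L'$ above $\nu$ has ramification index $e_\nu$ and trivial monodromy. A punctured disk transverse to $\nu'$ then lifts to the bounded domain $\mathbf H^N$, so the map extends across the puncture. By properness, $\nu'$ has a centre on $Y$. Hence
$$0\le\mathrm{ord}_{\nu'}\alpha=e_\nu\,\mathrm{ord}_\nu\alpha+m(e_\nu-1),$$
which is the required bound. □

### 3.3 The Galois groups of an area-preserving equation

**3.3.1 Theorem. –** *An area-preserving equation is not special if and only if $G_r=\Gamma_r$ for all $r$, over every extension of $K$. In that case, $\tilde G_r=\tilde\Gamma_r$ over every $(\sigma,\partial)$-field extension over which there is no compatible flow.*

For an equation that is not special, combine 2.2.1, 3.1.1 and 3.2.1.

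Conversely, a first integral $h$ gives a fixed covector $dh$, so $G_1\neq SL_2$. In case 2 of 1.1.1, $\psi$ preserves the translation invariant flat connection of the group. Take its normalised trace to $L_k$ and average over the resulting finite $\varphi$-orbit. This gives an invariant torsion-free connection. The subgroup $S^3\subset\Gamma_2$ fixes no such connection, so $G_2\ne\Gamma_2$. □

**3.3.2 Theorem. –** *Consider an area-preserving equation that is not special, over a $(\sigma,\partial)$-field $K$. It has at most one compatible flow $v$. A generic solution $x$ is free over $K$, unless $v$ exists and $\partial\circ x=x\circ v$.*

Two distinct compatible flows would differ by an invariant vector field, contrary to 3.1.1.

Suppose that there is no compatible flow. The arc $\exp(s\partial)\circ x$ defines a point of $\tilde J_r$ whose locus over $L$ is $\varphi$-stable. By 1.3, this locus is stable under $\tilde G_r=\tilde\Gamma_r$. The maps $y\mapsto y+c(s)$ act transitively on arcs, so the locus is all of $\tilde J_r$. The derivatives of orders $1,\dots,r$ of $x$ thus have transcendence degree $2r$ over $L$.

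Suppose that $v$ exists and $\partial x\ne xv$. Then $\exp(s\partial)\circ x\circ\exp(-sv)$ is a $K$-linear arc with nonzero tangent vector, and its locus in $J_r$ is $\varphi$-stable. The group $\Gamma_r$ is transitive on such arcs, as one sees from $SL_2$ and the maps
$$(y_1,y_2)\mapsto\bigl(a(y_1),\ y_2/a'(y_1)+b(y_1)\bigr).$$
So the locus is all of $J_r$. The coefficients of the arc up to order $r$ are rational in $x,\partial x,\dots,\partial^rx$, and we conclude as before. □

## 4. Discrete Painlevé equations

### 4.1 Sakai's surfaces

Let $\mathbf T$ be $\mathbf C$, $\mathbf C^*$ or an elliptic curve, and let $K=\mathbf C(\mathbf T)$. Let $\sigma$ be a translation of infinite order, $\partial$ a nonzero invariant derivation, and $\eta$ the dual differential.

**4.1.1 Definition. –** *A* discrete Painlevé equation *is an area-preserving equation over $K$ with a model $X$ such that:*

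- **(P1)** *$X$ is the plane blown up at nine $K$-points, possibly infinitely near, and $\varphi$ is an automorphism of $X$. The divisor $B=-\mathrm{div}\,\omega$ is effective and orthogonal to each of its components.*
- **(P2)** *$\varphi$ has infinite order on $\mathrm{Pic}\,X$.*
- **(P3)** *For general $t\in\mathbf T$, if a $2$-cycle of $X_t\setminus B_t$ is homologous in $X_t$ to a nonzero multiple of $B_t$, then the integral of $\omega$ over it is nonzero and does not vary with $t$.*

These are the properties given by Sakai's construction [Sk], for all values of the parameters, after replacing $\varphi$ by a power if necessary. This replacement does not affect the results on solutions below.

Up to normalisation, the integral in (P3) is a multiple of the step, taken modulo the periods of the parameter group. So (P3) says that the step has infinite order. For (0), it says that $q$ is not a root of unity.

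Let $\delta$ be the class of $B$. Then $\delta^2=0$, and $\delta^\perp/\mathbf Z\delta$ is the negative definite lattice $E_8$. Some power of $\varphi$ acts trivially on this quotient. It then acts on $\mathrm{Pic}\,X$ as a translation
$$\beta\mapsto\beta+(\beta\cdot\delta)\tau-\bigl(\beta\cdot\tau+\tfrac12\tau^2(\beta\cdot\delta)\bigr)\delta,\tag{1}$$
with $\tau\in\delta^\perp$. By (P2), $\tau^2<0$. The $n$-th power of (1) is obtained by replacing $\tau$ with $n\tau$. Hence every periodic class is orthogonal to $\delta$ and $\tau$.

**4.1.2 Lemma. –** *Over any algebraically closed extension of $K$, the periodic irreducible curves of $X$ are the components of $B$ and finitely many $(-2)$-curves disjoint from $B$. They are all defined over $K$.*

Let $C\not\subset B$ be periodic. Since $C\cdot B=0$, it is disjoint from $B$. Adjunction and the Hodge index theorem give $C^2\in\{0,-2\}$.

If $C^2=0$, then $C\in|mB|$ for some $m>0$. That linear system then has a member disjoint from $B$ over $K$ as well, hence on a general complex fibre. The integral of $\omega$ over an algebraic curve is zero, which contradicts (P3).

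So $C^2=-2$. Two such curves with the same class modulo $\delta$ have intersection $-2$, so they coincide. Since $E_8$ has finitely many roots, there are finitely many such curves.

Finally, every curve listed is either the support of $B$ or a negative curve, alone in its class. All classes are defined over $K$ by (P1). □

Write $N$ for the union of these $(-2)$-curves, and put $U=X\setminus(B\cup N)$.

**4.1.3 Proposition. –** *A discrete Painlevé equation is not special.*

The level sets of a first integral would give infinitely many periodic curves. So there is no first integral.

Suppose that there is a cover $(k(G),\psi)$ as in 1.1.1. For a nef divisor $M$ on a model of $k(G)$, put $d_n(M)=\psi^{n*}M\cdot M$, computed on a common model.

If $H$ is the pull-back of an ample divisor of $X$, then (1) and the projection formula give $d_n(H)=O(n^2)$. Since $H$ is big, $cH-M$ is equivalent to an effective divisor for some $c$. Therefore
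$$d_n(M)\le c^2d_n(H)=O(n^2).$$

Let $G=\mathbf G_m^2$, and let $A\in GL_2(\mathbf Z)$ be the linear part of $\psi$. For $M=\mathcal O(1,1)$, the number $d_n(M)$ is the sum of the absolute values of the entries of $A^n$. The eigenvalues of $A$ are thus roots of unity. A power of $\psi$ preserves the subfield generated by some nontrivial character, and 1.2.1(b) gives a first integral.

Let $G$ be an abelian surface, with origin at a fixed point of $\psi$. The same bound shows that a power of $\psi$ is unipotent on the Néron–Severi group. Replace $\psi$ by that power. For $M$ ample, the leading coefficient of the polynomial $n\mapsto\psi^{n*}M$ is a fixed nonzero nef rational class.

Let $\mathcal L$ represent a multiple of this class. The bundle $\mathcal L\otimes[-1]^*\mathcal L$ depends only on the class, so it is invariant. It is ample, or pulled back from an ample bundle on an elliptic quotient. By 1.2.1(a), the sections of its powers give a first integral.

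Both cases are contradictory. □

**4.1.4 Proposition. –** *A discrete Painlevé equation has no compatible flow over any $(\sigma,\partial)$-extension $K'$ of $K$.*

Let $v$ be one. Its polar curves are permuted by $\varphi$, so $v$ is regular on $U_{K'}$ by 4.1.2. Write $\mathrm{Lie}_v\,\omega=f\omega$. The function $f$ is fixed by $\varphi$, so $f\in K'$.

A regular lift of $\partial$ computes the Gauss–Manin connection. Hence
$$\nabla_\partial[\omega]=f[\omega]\quad\text{in}\quad H^2_{dR}(U/K)\otimes K'.$$

The classes $\delta$ and $\tau$ are orthogonal to all components of $B\cup N$. They are therefore represented by cycles in $U_t$. By (P3), the period over a representative of $\delta$ is a nonzero constant. This shows first that $[\omega]\ne0$, so that $f\in K$, and then that $f=0$. All periods of $\omega$ on $U_t$ are thus locally constant in $t$.

Take $t$ very general and a cycle $\gamma\subset U_t$ of class $\tau$. Move it by the power of $\varphi$ that acts as (1), and transport it back to $U_t$ along a path. We obtain a cycle $\gamma'$ with the same period and with class $\tau-\tau^2\delta$. Then $\gamma-\gamma'$ contradicts (P3). □

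### 4.2 The Galois groupoid

Combining 4.1.3 and 4.1.4 with 3.3.1 and 3.3.2, we obtain:

**4.2.1 Theorem. –** *For a discrete Painlevé equation, $\tilde G_r=\tilde\Gamma_r$ for all $r$, over every $(\sigma,\partial)$-extension $K'$ of $K$. Every solution that is generic over $K'$ is free over $K'$.* □

Regard $\varphi$ as a birational map of the complex threefold with function field $L$. Its *Galois groupoid*, in the sense of Malgrange, consists of the local biholomorphisms that preserve all $\varphi$-invariant rational functions on the frame bundles of this threefold.

**4.2.2 Corollary. –** *The Galois groupoid of a discrete Painlevé equation consists of all local transformations preserving $\eta$ and $\eta\wedge\omega$.*

The bundle of all $r$-frames is associated with the torsor of moving frames. Its fibre is the full jet group $D_r$ in three variables.

The level sets of an invariant function are $\varphi$-stable, so the function is fixed by $\tilde G_r=\tilde\Gamma_r$. It is then a rational function on $\tilde\Gamma_r\backslash D_r$ with coefficients in $L$. There $\varphi$ acts on the coefficients alone, so the function is defined over $L^\varphi=\mathbf C$. Such functions are exactly the rational functions of the Taylor coefficients of $\eta$ and $\eta\wedge\omega$ in the frame. □

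### 4.3 Irreducibility

A *solution* in an extension $\Omega$ is a point of $(X\setminus B)(\Omega)$ intertwining $\varphi$ and $\sigma$. For instance, $\Omega$ may be a field of meromorphic functions.

If its transcendence degree over $K$ is $0$, the solution is algebraic. If it is $1$, the solution lies on a $(-2)$-curve by 4.1.2. The equation is homographic on that curve, and the solution is said to be of *Riccati type*. All other solutions are generic, and we call them *transcendents*.

Lemma 4.1.2 has the following consequence, which plays the role of Umemura's condition (J) [Um].

**(J)** *Over any difference field containing $K$, a transcendent has transcendence degree $0$ or $2$.*

Indeed, degree $1$ would put it on a periodic curve, and such a curve is defined over $K$.

**4.3.1 Definition. –** *An extension $K'$ of $K$ is* classical *if there is a tower of $(\sigma,\partial)$-fields $K=K_0\subset\dots\subset K_m=K'$ in which each $K_{i+1}$ is of one of the following kinds.*

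(a) *It has differential transcendence degree at most $1$ over $K_i$.*

(b) *It is $K_i\langle Y\rangle$, where $\sigma Y=AY$ is a linear system over $K_i$, or a translation equation on a connected complex algebraic group with $A$ defined over $K_i$.*

Kind (a) includes adjoining algebraic elements, solutions of arbitrary algebraic differential equations, a $\sigma$-constant, or a solution of a first order equation $P(y,\sigma y)=0$.

**4.3.2 Theorem. –** *A transcendent $x$ in a $(\sigma,\partial)$-field $\Omega$ is free over every classical extension of $K$ contained in $\Omega$.*

By 4.2.1, it suffices to show that if $x$ is generic over $K_i$, then it is generic over $K_{i+1}$. If not, it is algebraic over $K_{i+1}$ by (J).

In case (a) this is impossible. Since $x$ is free over $K_i$, it has differential transcendence degree $2$ over it.

In case (b) we use a base extension, as in [Ni1]. The solution $x$ is algebraic over $K_i(Y,\dots,\partial^rY)$ for some $r$. The $r$-jet of $Y$ satisfies a system of the same kind.

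Pass to algebraic closures, and take a large extension $k$ of $\overline K_i$ that is linearly disjoint from $\overline\Omega$. Then $x$ is generic over $k$. The jet system has a fundamental solution over $k$, so
$$k(Y,\dots,\partial^rY)=k(c_1,\dots,c_l),\qquad\sigma c_j=c_j.$$
Adjoining one $c_j$ lowers the transcendence degree of $x$ by at most $1$. By (J), it does not lower it at all. This is a contradiction. □

## 5. Additional results

### 5.1 Relations between transcendents

The next theorem is a discrete counterpart, with derivatives included, of the geometric triviality studied in [NP]. The related model-theoretic notions for difference fields are in [CH].

**5.1.1 Theorem. –** *Let $x_1,\dots,x_m\in\Omega$ be transcendents of discrete Painlevé equations over the same $K$. Their coordinates and all derivatives of these are algebraically independent over $K$, unless some $x_j$ is algebraic over some $K(x_i)$ with $i\ne j$.*

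Take a minimal differentially dependent family. By 4.2.1, $m\ge2$. By 4.2.1 and (J), each member is algebraic over the differential field generated by the others. Let $V_i$ be the tangent module of the $i$-th equation.

Fix $i\ne j$, and let $K'$ be the differential field generated over $K$ by the remaining members. Both $x_i$ and $x_j$ are free over $K'$. Let $r\ge0$ be minimal such that $x_j$ is algebraic over $K'(x_i,\dots,\partial^rx_i)$.

Differentiating $x_j$ with respect to $\partial^rx_i$ gives a nonzero $\sigma$-equivariant map $S_{ij}:V_i\to V_j$. It is defined over a finite extension of $K'(x_i,\dots,\partial^rx_i)$.

A nonzero kernel would give a proper nonempty $\varphi$-stable closed subset of $\tilde J_r\times\mathbf P(V_i)$. But $\tilde G_{r+1}=\tilde\Gamma_{r+1}$ is transitive on this space. So $S_{ij}$ is invertible.

Suppose $r>0$. The jacobian matrix of $x_j,\dots,\partial^lx_j$ with respect to $\partial^rx_i,\dots,\partial^{r+l}x_i$ is block triangular with diagonal blocks $S_{ij}$. Hence $x_j$ is differentially independent of $K'(x_i)$, in the sense that all its derivatives are algebraically independent over that field. This contradicts the algebraicity of $x_i$ over $K'\langle x_j\rangle$. So $r=0$ for every pair $i\ne j$.

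Suppose $m\ge3$, and put $K''=K\langle x_3,\dots,x_m\rangle$. Then $S_{32}^{-1}S_{12}$ is an isomorphism $V_1\simeq V_3$ over $K''(x_1,x_2)$, a finite extension of $K''(x_1)$. The module $V_3$ is defined over $K''$, so it becomes trivial over a large, linearly disjoint extension of $\overline{K''}$. The first equation then has an invariant vector field on a cover, contrary to 3.1.1 and 4.1.3.

Therefore $m=2$, and $x_2$ is algebraic over $K(x_1)$. □

### 5.2 Poincaré functions of Hénon maps

We end with an analogue in order two of Ritt's theorem [Ri].

**5.2.1 Theorem. –** *Let $a,q\in\mathbf C^*$, and let $p\in\mathbf C[y]$ have degree $d\ge2$. Let $f$ be meromorphic on $\mathbf C^*$ and not algebraic over $\mathbf C(t)$, with*
$$f(qt)+af(t/q)=p(f(t)).$$
*Then $f(t)$, $f(qt)$ and all their derivatives are algebraically independent over $\mathbf C(t)$.*

Take $\partial=t\,d/dt$ and $L=\mathbf C(t)(x_0,x_1)$. The automorphism is $\varphi x_n=x_{n+1}$, where $x_{n+1}+ax_{n-1}=p(x_n)$. It multiplies $dx_0\wedge dx_1$ by $a$, so the base extension of 1.1 makes the equation area-preserving.

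For a degree ordering, the relations have pairwise coprime leading terms $x_n^d$, so they form a Gröbner basis. The monomials $\prod x_n^{e_n}$ with $0\le e_n<d$ are therefore a basis of $k[x_0,x_1]$, and $\varphi$ shifts them. No nonconstant polynomial is an eigenvector of a power of $\varphi$, so the affine plane has no periodic curve. In particular, there is no first integral, and $(f(t),f(qt))$ is a generic solution.

A cover has periodic branch curves, so it is unramified over the affine plane and hence trivial. If it were as in case 2 of 1.1.1, the group would be $\mathbf G_m^2$. The zeros and poles of its characters would then form a nonempty periodic curve in the plane, which is impossible.

The equation is thus not special. Its compatible flow is the extension of $\partial$ that kills $x_0$ and $x_1$. Since $\partial f\ne0$, Theorem 3.3.2 applies. □

## References

[ADH] **Adamczewski B., Dreyfus T. and Hardouin C., 2021.** Hypertranscendence and linear difference equations, *J. Amer. Math. Soc.* 34.

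[BC] **Brunebarbe Y. and Cadorel B., 2020.** Hyperbolicity of varieties supporting a variation of Hodge structure, *Int. Math. Res. Not.*

[Br1] **Brunella M., 2015.** *Birational Geometry of Foliations*, IMPA Monographs 1, Springer.

[Br2] **Brunella M., 2003.** Subharmonic variation of the leafwise Poincaré metric, *Invent. Math.* 152.

[Ca] **Casale G., 2008.** Le groupoïde de Galois de $P_1$ et son irréductibilité, *Comment. Math. Helv.* 83.

[CD] **Casale G. and Davy D., 2020.** Galois groupoid and confluence of difference equations, preprint.

[CF] **Cantat S. and Favre C., 2003.** Symétries birationnelles des surfaces feuilletées, *J. reine angew. Math.* 561.

[CH] **Chatzidakis Z. and Hrushovski E., 1999.** Model theory of difference fields, *Trans. Amer. Math. Soc.* 351.

[CL] **Cantat S. and Loray F., 2009.** Dynamics on character varieties and Malgrange irreducibility of Painlevé VI equation, *Ann. Inst. Fourier* 59.

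[CR] **Casale G. and Roques J., 2008.** Dynamics of rational symplectic mappings and difference Galois theory, *Int. Math. Res. Not.*

[CS] **Corlette K. and Simpson C., 2008.** On the classification of rank-two representations of quasiprojective fundamental groups, *Compos. Math.* 144.

[De] **Deligne P., 1990.** Catégories tannakiennes, in *The Grothendieck Festschrift* II, Birkhäuser.

[Gr] **Granier A., 2011.** A Galois $D$-groupoid for $q$-difference equations, *Ann. Inst. Fourier* 61.

[JS] **Jimbo M. and Sakai H., 1996.** A $q$-analog of the sixth Painlevé equation, *Lett. Math. Phys.* 38.

[LPT] **Loray F., Pereira J. V. and Touzet F., 2016.** Representations of quasi-projective groups, flat connections and transversely projective foliations, *J. Éc. polytech. Math.* 3.

[Ma] **Malgrange B., 2001.** Le groupoïde de Galois d'un feuilletage, *Monogr. Enseign. Math.* 38.

[Mc] **McQuillan M., 2008.** Canonical models of foliations, *Pure Appl. Math. Q.* 4.

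[Ni1] **Nishioka S., 2010.** Decomposable extensions of difference fields, *Funkcial. Ekvac.* 53.

[Ni2] **Nishioka S., 2012.** Irreducibility of $q$-Painlevé equation of type $A_6^{(1)}$ in the sense of order, *J. Difference Equ. Appl.* 18.

[NP] **Nagloo J. and Pillay A., 2017.** On algebraic relations between solutions of a generic Painlevé equation, *J. reine angew. Math.* 726.

[ORS] **Ohyama Y., Ramis J.-P. and Sauloy J., 2020.** The space of monodromy data for the Jimbo–Sakai family of $q$-difference equations, *Ann. Fac. Sci. Toulouse* 29.

[Ri] **Ritt J. F., 1926.** Transcendental transcendency of certain functions of Poincaré, *Math. Ann.* 95.

[Sa] **Sauloy J., 2003.** Galois theory of Fuchsian $q$-difference equations, *Ann. Sci. Éc. Norm. Sup.* 36.

[Sk] **Sakai H., 2001.** Rational surfaces associated with affine root systems and geometry of the Painlevé equations, *Comm. Math. Phys.* 220.

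[Um] **Umemura H., 1990.** Second proof of the irreducibility of the first differential equation of Painlevé, *Nagoya Math. J.* 117.
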